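\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Smoluchowski's growth law for coalescing Brownian droplets\\ at positive volume fraction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study infinitely many spherical droplets in $\R^d$, $d\geq2$, which diffuse with a coefficient $m^{-\alpha}$ depending on their mass $m$ and merge on contact. For $\alpha>-2/d$ and every volume fraction below an explicit threshold ($1/2$ in the plane, $0.209\ldots$ in space) we prove that the dynamics is well defined for all times and that the typical mass is of order $t^{d/(2+\alpha d)}$. For the Stokes--Einstein law in three dimensions this gives the orders predicted by Smoluchowski: the concentration is comparable to $1/t$ and the mean radius to $t^{1/3}$. No mean field limit is taken. We use the functional that yields localization in multicomponent coagulation equations, with the position of a droplet in the role of its composition.
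\end{abstract}

\textbf{Keywords:} Brownian coagulation; infinite particle systems; localization; coarsening; gelation.

\tableofcontents

\section{Introduction}

\subsection{Motivation}

The subject of this paper is the particle system behind the theory of Brownian coagulation. A droplet of mass $m$ is a closed ball in $\R^d$ of radius
\[
r(m)=a\,m^{1/d},
\]
whose centre performs a Brownian motion with covariance $m^{-\alpha}\,\mathrm{Id}$ per unit time. Different droplets move independently. As soon as two of them, with masses $m,m'$ and centres $X,X'$, have a common point, they merge according to
\begin{equation}\label{merge}
(m,X),\ (m',X')\ \longrightarrow\ \Big(m+m',\ \frac{mX+m'X'}{m+m'}\Big).
\end{equation}
The fraction $\phi$ of space covered by the droplets is conserved. The new droplet may overlap further ones, so one contact can start an instantaneous cascade of mergers. The main example is $d=3$, $\alpha=1/3$, the Stokes--Einstein law, for which the diffusivity is inversely proportional to the radius.

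If $d\geq3$ and correlations are neglected, one arrives at Smoluchowski's equation \cite{S16} with a kernel proportional to
\[
\big(m^{-\alpha}+m'^{-\alpha}\big)\big(m^{1/d}+m'^{1/d}\big)^{d-2}.
\]
Its homogeneity is $\gamma=1-\alpha-2/d$. For $\gamma<1$ this predicts that the typical mass grows like $t^z$, where
\begin{equation}\label{z}
z=\frac1{1-\gamma}=\frac{d}{2+\alpha d}.
\end{equation}
In the main example $z=1$, so the concentration should decay like $1/t$ and the radius should grow like $t^{1/3}$. Growth laws of this kind are used for aerosols, emulsions and phase separating mixtures \cite{BS,Fried,Sig}, and the droplet model has been simulated in \cite{Mea}. The problem that we address is whether \eqref{z} is the exponent of the particle system itself.

Rigorous derivations of Smoluchowski's theory from Brownian particles go back to \cite{LN}; masses and mass dependent diffusivities were included in \cite{HR}. These results concern a limit in which $\phi\to0$ and a particle has a bounded number of collisions. They do not give the long time behaviour at fixed $\phi$. Indeed, at fixed $\phi$ the radii remain comparable to the distances between droplets, so the system does not become more dilute with time.

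The long time behaviour is known for coalescing random walks \cite{BG,BK}, whose size and speed do not change in a collision. It is also known for the one-dimensional cluster--cluster model, in which lattice intervals of length $m$ jump at rate $m^{-\alpha}$. There the order $t^{1/(2+\alpha)}$ was obtained in \cite{BPS}. The higher dimensional version of that model, whose clusters do not rearrange into balls, is studied in \cite{BPSS}. For the rule \eqref{merge} in three dimensions the closest result is \cite{NV}. It treats one moving droplet among Poisson distributed droplets at rest, and proves well-posedness and a growth law for small $\phi$. When $d\geq2$ and all the droplets move, to our knowledge neither the growth exponent nor the global existence of the infinite system has been established. We obtain both.

Our starting point is the work of Ferreira, Lukkarinen, Nota and Vel\'azquez \cite{FLNV} on multicomponent coagulation equations. There a cluster carries an additive vector $P$ besides its mass $m$, and the central tool is the test function $\psi(m,P)=|P|^2/m$, which satisfies
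\begin{equation}\label{key}
\psi(m,P)+\psi(m',P')-\psi(m+m',P+P')=\frac{mm'}{m+m'}\Big|\frac Pm-\frac{P'}{m'}\Big|^2 .
\end{equation}
Summing \eqref{key} over all collisions, they show that the compositions $P/m$ localize at a single value. We apply \eqref{key} with $P/m$ equal to the centre of the droplet, in which case it is the parallel axis theorem. Droplets merge only when they touch, so the right-hand side is now bounded from above by the geometry. The sum over the history of a droplet shows that its material is localized near its centre, up to the distance covered by diffusion. On the other hand, this material was initially spread over a volume $1/\phi$ times that of the droplet. Hence a large droplet can only be formed by a large diffusive displacement. This single inequality excludes infinite cascades and gives the upper bound on the growth.

Several other ideas are borrowed. Bounding a coarsening rate by the transport that it requires is in the spirit of \cite{KO}, and displacements caused by mergers are also estimated in \cite{NV}. We construct the dynamics on short time intervals as in \cite{Har}, with the multiscale percolation argument of \cite{Gou}. For the lower bound on the growth we group nearby particles as in \cite{BG}, and use moments of order less than one as in \cite{EM06} and \cite[Section 5]{FLNV}.

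\subsection{Notations}

Throughout, $d\geq2$, $0<a<1/2$, and $\omega_d$ is the volume of the unit ball. The initial droplets have unit mass and are called \emph{grains}. They are indexed by $i\in\Z^d$ and centred at
\[
x_i=i+\xi_i,\qquad |\xi_i|_\infty<\tfrac12-a,
\]
where the $\xi_i$ are independent with an arbitrary common law. Thus the grains are disjoint and $\phi=\omega_da^d$. The \emph{data} of grain $i$ are $\xi_i$ and a standard Brownian motion $B_i$ in $\R^d$. All of them are independent. We write $(\F_t)$ for the augmented filtration generated by all the $\xi_i$ and $B_i$.

The cardinality of $S\subset\Z^d$ is $|S|$, its diameter in the maximum norm is $\diam S$, and $V_L(x)=\{i\in\Z^d:|i-x|_\infty\leq L\}$. The norm of $L^p(\Pb)$ is $\|\cdot\|_p$. A \emph{dyadic} number is one of $1,2,4,\ldots$ Positive constants $c,C$ may depend on $d,\alpha,\phi$ and on fixed exponents. Except in Section \ref{SecEx}, they do not depend on time. We write $f\asymp g$ if $cg\leq f\leq Cg$. Finally,
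\begin{equation}\label{phid}
\phi_d=\Big(\frac{d\,(2^{2/d}-1)}{d+2}\Big)^{d/2},\qquad\text{so that}\quad \phi_2=\tfrac12,\quad \phi_3=0.2092\ldots
\end{equation}

\subsection{Main results}

A solution is a family of partitions of the grains into finite sets, the droplets, which follow the rules above. It is made precise in Definition \ref{DefSol}. We denote by $S_t(i)$ the droplet containing grain $i$ at time $t$, and set
\[
m_t=|S_t(0)|.
\]
The first result says that the infinite system is well posed. In particular, no infinite droplet appears in finite time.

\begin{theorem}\label{ThmEx}
Let $\alpha>-2/d$ and $\phi<\phi_d$. Almost surely, for every $\Lambda\subset\Z^d$ and $T>0$ there is exactly one solution on $\Lambda$ in $[0,T]$. For each $i\in\Lambda$, the family $(S_t(i))_{t\leq T}$ agrees with that of the finite system $\Lambda\cap V_n(0)$ for all large $n$. The resulting global solution on $\Z^d$ is adapted and covariant under translations, and $m_t$ has finite moments of all orders.
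\end{theorem}

Our main result identifies the growth exponent.

\begin{theorem}\label{ThmMain}
Let $\alpha>-2/d$ and $\phi<\phi_d$, and let $z$ be given by \eqref{z}. Then
\begin{equation}\label{law}
\E\, m_t^{\,q}\asymp t^{zq},\qquad t\geq1,
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(i)] $-1/z<q\leq 2/d$;
\item[(ii)] $\alpha\leq0$ and $q>-1/z$;
\item[(iii)] $\alpha>0$, $z<2$ and $q\in\R$.
\end{itemize}
In particular, the laws of $m_t/t^z$, $t\geq1$, are tight in $(0,\infty)$.
\end{theorem}

If $d\leq4$, the condition $z<2$ holds for every $\alpha>0$. In the plane there is no logarithmic correction, in contrast with coalescing random walks \cite{BG}.

The moments that are customary in coagulation theory are taken per unit volume:
\[
\mathcal M_k(t)=\E\sum_{S}|S|^k,
\]
where the sum runs over the droplets whose centre at time $t$ is in $[0,1)^d$. Lemma \ref{LemMT} gives $\mathcal M_k(t)=\E\,m_t^{k-1}$. Case (iii) therefore contains the following statement about the classical model.

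\begin{corollary}
Let $d=3$, $\alpha=1/3$ and $\phi<\phi_3$. Then $\mathcal M_k(t)\asymp t^{k-1}$ for $t\geq1$ and every $k\in\R$. In particular the concentration and the mean radius of the droplets satisfy
\[
\mathcal M_0(t)\asymp t^{-1},\qquad a\,\mathcal M_{1/3}(t)/\mathcal M_0(t)\asymp t^{1/3}.
\]
\end{corollary}

The value $-2/d$, which corresponds to $\gamma=1$, cannot be lowered.

\begin{theorem}\label{ThmGel}
Let $\alpha<-2/d$. Then, however small $\phi$ is, there is no adapted and covariant solution on $\Z^d$ in $[0,\infty)$.
\end{theorem}

\begin{remark}
The constants in \eqref{law} depend on $\phi$. We do not prove that $m_t/t^z$ converges in law, and we do not claim that $\phi_d$ is optimal. The value $\alpha=-2/d$ is not treated.
\end{remark}

\subsection{Plan of the paper}

Section \ref{SecDef} defines the dynamics. Section \ref{SecLoc} derives the localization estimate from \eqref{key}. In Section \ref{SecEx} this estimate is used to prove Theorem \ref{ThmEx}. Section \ref{SecMom} bounds the positive moments of $m_t$ and gives two estimates for the decrease of its negative moments. They are combined in Section \ref{SecLong} to prove Theorems \ref{ThmMain} and \ref{ThmGel}.

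\section{Definitions and auxiliary results}\label{SecDef}

Let $U\subset\Z^d$ be finite. The \emph{$U$-system} is the following deterministic function of the data of the grains in $U$. Its state is a partition of $U$ into droplets $S$, each with a centre $X_S$, the radius $r(|S|)$ and a \emph{leader} $j(S)\in S$. Initially the droplets are the grains. While the balls are disjoint, the centres move by
\[
dX_S=|S|^{-\alpha/2}\,dB_{j(S)} .
\]
When some balls intersect, we choose the intersecting pair whose pair of leaders is first in the lexicographic order, and merge it by \eqref{merge}. The new droplet takes the leader of the heavier one, or the lexicographically smaller leader if the masses are equal. This is repeated, with no lapse of time, until the balls are disjoint. The state at time $t$ is always the state after these mergers.

Distinct droplets have distinct leaders, so they are driven by independent Brownian motions, as required. The leaders serve to couple the systems for different $U$.

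\begin{lemma}\label{LemCons}
Suppose that $U'$ is a union of droplets of the $U$-system at time $t$. Then in $[0,t]$ the $U'$-system is the restriction of the $U$-system to $U'$.
\end{lemma}

\begin{proof}
Up to time $t$ no droplet in $U'$ merges with one outside $U'$. The motion of a droplet depends only on its mass and leader. A pair merged inside $U'$ is first among all intersecting pairs, hence first among those in $U'$. At the end of each cascade no intersecting pair is left in $U'$. Thus the restriction obeys the rules of the $U'$-system.
\end{proof}

We use this property to define the infinite system.

\begin{definition}\label{DefSol}
A \emph{solution} on $\Lambda\subset\Z^d$ in $[0,T]$ is a family $(\Pi_t)_{t\leq T}$ of partitions of $\Lambda$ into finite sets with the following property. If $s\leq t\leq T$ and $U$ is a finite union of blocks of $\Pi_t$, then the droplets of the $U$-system at time $s$ are blocks of $\Pi_s$. Solutions in $[0,\infty)$ are defined in the same way. A random solution on $\Z^d$ is \emph{adapted} if $\Pi_t$ is $\F_t$-measurable for each $t$. It is \emph{covariant} if it is a measurable function of the data which commutes with the translations of $\Z^d$.
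\end{definition}

For finite $S$, let $t_S\in[0,\infty]$ be the first time at which the $S$-system consists of one droplet. A block $S\in\Pi_t$ has $t_S\leq t$, and we give it the centre and leader of that droplet. By Lemma \ref{LemCons}, these are also its centre and leader in the system of any finite union of blocks containing it. In particular, distinct blocks occupy disjoint balls. The same lemma shows that finite systems are solutions.

Let $X_i(t)$ be the centre of $S_t(i)$. We split it as
\begin{equation}\label{split}
X_i(t)=x_i+W_i(t)+J_i(t),
\end{equation}
where $J_i$ is the sum of the jumps caused by mergers and $W_i$ is continuous, with $W_i(0)=0$.

\begin{lemma}\label{LemJump}
For $s\leq t$ we have $|J_i(t)-J_i(s)|\leq 2d\,\big[r(|S_t(i)|)-r(|S_s(i)|)\big]$.
\end{lemma}

\begin{proof}
Let a droplet of mass $m$ merge with one of mass $m'$. Put $w=m'/(m+m')$ and $\bar r=r(m+m')$. The centre moves by at most $2w\bar r$, and the radius grows by $\bar r\,(1-(1-w)^{1/d})\geq w\bar r/d$. Summing over the mergers gives the claim.
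\end{proof}

The next lemma is an instance of the mass transport principle \cite[Chapter 8]{LP}.

\begin{lemma}\label{LemMT}
Consider a covariant solution. Let $g_i\geq0$ and $g(S)\geq0$ be random variables attached covariantly to the grains and to the droplets of $\Pi_t$. Then, for every integer $L\geq1$,
\begin{align}
\E\Big[\frac1{m_t}\sum_{i\in S_t(0)}g_i\Big]&=\E\,g_0,\label{MT1}\\
\E\sum_{S\in\Pi_t,\ X_S\in[0,L)^d}g(S)&=L^d\,\E\,\frac{g(S_t(0))}{m_t}.\label{MT2}
\end{align}
\end{lemma}

\begin{proof}
A covariant $f(i,j)\geq0$ satisfies $\E f(0,j)=\E f(-j,0)$, so $\E\sum_jf(0,j)=\E\sum_jf(j,0)$. With $S=S_t(i)$, take $f(i,j)=g_i\one\{j\in S\}/|S|$ for \eqref{MT1}. Taking $f(i,j)=g(S)\one\{X_S\in j+[0,1)^d\}/|S|$ gives \eqref{MT2} for $L=1$, and we sum over unit cubes.
\end{proof}

\section{Proof of the localization estimate}\label{SecLoc}

This section is deterministic. It uses only the rule \eqref{merge}, and holds for any continuous motion between mergers. We first bound the right-hand side of \eqref{key} for droplets in contact.

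\begin{lemma}\label{LemElem}
Let $b=2/d$ and $c_d=(2^b-1)^{-1}$. For $m,m'>0$,
\[
\frac{mm'}{m+m'}\big(m^{1/d}+m'^{1/d}\big)^2\leq c_d\big[(m+m')^{1+b}-m^{1+b}-m'^{1+b}\big].
\]
\end{lemma}

\begin{proof}
By homogeneity we may take $m=(1+w)/2$ and $m'=(1-w)/2$. By concavity of the power $1/d$, the left-hand side is at most $2^{-b}(1-w^2)$. The bracket equals
\[
1-2^{-b}\sum_{k\geq0}\binom{1+b}{2k}w^{2k}.
\]
These binomial coefficients are nonnegative, since $0<b\leq1$. Thus the bracket is a concave function of $w^2\in[0,1]$, with the values $1-2^{-b}$ and $0$ at the endpoints. It is therefore at least $(1-2^{-b})(1-w^2)$.
\end{proof}

\begin{proposition}\label{PropLoc}
Let $S$ be a droplet of mass $m$ of a finite system at time $t$, and put $y_i=x_i+W_i(t)$. Then
\begin{equation}\label{loc}
\sum_{i\in S}|y_i-X_S|^2\leq c_d\,a^2\,m^{1+2/d}.
\end{equation}
If $\phi<\phi_d$, there is $\delta=\delta(d,\phi)>0$ such that
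\begin{equation}\label{size}
\delta\,m^{1/d}\leq\sqrt d+\Big(\frac1m\sum_{i\in S}|W_i(t)|^2\Big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
We attach to each droplet $A$ the additive vector $P_A=\sum_{i\in A}y_i$. Between mergers, $X_A$ and all the $y_i$ with $i\in A$ have the same increments. At a merger the $y_i$ do not change. By \eqref{merge}, it follows that $X_A=P_A/|A|$ at all times. Hence
\[
I_A:=\sum_{i\in A}|y_i-X_A|^2=\sum_{i\in A}|y_i|^2-\psi(|A|,P_A).
\]
This quantity vanishes for a grain and is constant between mergers. When $A$ and $A'$ merge, \eqref{key} gives
\[
I_{A\cup A'}=I_A+I_{A'}+\frac{|A||A'|}{|A|+|A'|}\,|X_A-X_{A'}|^2 .
\]
At that moment $|X_A-X_{A'}|\leq a(|A|^{1/d}+|A'|^{1/d})$. Lemma \ref{LemElem} and induction on the mergers yield \eqref{loc}.

Let $Q_i=i+[-\frac12,\frac12)^d$. The union of the $Q_i$ with $i\in S$ has volume $m$. Among sets of this volume, the integral of $|y-X_S|^2$ is smallest for a ball centred at $X_S$. Therefore
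\[
\sqrt{\frac d{d+2}}\Big(\frac m{\omega_d}\Big)^{1/d}\leq\Big(\frac1m\sum_{i\in S}\int_{Q_i}|y-X_S|^2\,dy\Big)^{1/2}.
\]
On $Q_i$ we write $y-X_S=(y-x_i)-W_i(t)+(y_i-X_S)$, where $|y-x_i|\leq\sqrt d$. Minkowski's inequality and \eqref{loc} give \eqref{size} with
\[
\delta=\omega_d^{-1/d}\Big(\sqrt{\frac d{d+2}}-\sqrt{c_d}\;\phi^{1/d}\Big).
\]
By \eqref{phid}, this is positive exactly when $\phi<\phi_d$.
\end{proof}

\section{Global existence and uniqueness for the infinite system}\label{SecEx}

In this section $\alpha>-2/d$ and $\phi<\phi_d$. We fix $T>0$, on which the constants may depend. Any droplet of any solution in $[0,T]$ is a set with $t_S\leq T$, and this condition involves only the data in $S$. We estimate all such sets at once.

\begin{lemma}\label{LemTail}
Let $\eta(L)$ be the probability that there is a finite set $S\ni0$ with $t_S\leq T$ and $\diam S>L$. Then $L^p\eta(L)\to0$ as $L\to\infty$, for every $p$.
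\end{lemma}

\begin{proof}
Let $\beta_i=1+\max_{s,s'\leq T}|B_i(s)-B_i(s')|$. Take $S$ with $t_S\leq T$, and put $m=|S|$, $\beta=\max_{i\in S}\beta_i$ and $\alpha_-=\max\{-\alpha,0\}$. We follow a grain $i$ in the $S$-system. The leader of its droplet changes only when the mass at least doubles. So $[0,t_S]$ splits into at most $1+\log_2m$ intervals with a fixed leader $j$.

On such an interval the increment of $W_i$ is $\int h\,dB_j$, where $h$ is a monotone step function with $0<h\leq m^{\alpha_-/2}$. Write $h=\int_0^\infty\one\{h>v\}\,dv$. Each set $\{h>v\}$ is an interval, so the increment has length at most $m^{\alpha_-/2}\beta$. With $\varepsilon=\frac12(\frac1d-\frac{\alpha_-}2)>0$ we obtain
\[
|W_i(t_S)|\leq(1+\log_2m)\,m^{\alpha_-/2}\beta\leq Cm^{1/d-\varepsilon}\beta .
\]
Now \eqref{size} gives $m^\varepsilon\leq C\beta$, and then \eqref{loc} gives $\diam S\leq Cm\beta\leq C\beta^{1+1/\varepsilon}$. If $0\in S$ and $\diam S=D$, then $S\subset V_D(0)$. Hence
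\[
\eta(L)\leq\sum_{D>L}(2D+1)^d\;\Pb\big(\beta_0\geq cD^{\varepsilon/(1+\varepsilon)}\big).
\]
The claim follows because $\beta_0$ has Gaussian tails.
\end{proof}

For an interval $I\subset(0,T]$, let $G_I$ be the graph on $\Z^d$ in which two grains are adjacent if they belong to a common finite set $S$ with $t_S\in I$.

\begin{lemma}\label{LemPerc}
There is $\tau_0>0$ such that, if $I$ has length at most $\tau_0$, all the components of $G_I$ are almost surely finite.
\end{lemma}

\begin{proof}
We first note that $\Pb(t_S=t)=0$ for $|S|\geq2$ and $t\in[0,T]$. Let $\sigma_0=0$, and let $\sigma_1<\sigma_2<\dots$ be the finitely many times at which the $S$-system has mergers. The balls are disjoint at time $\sigma_k$. The event $\sigma_{k+1}=t$ requires that $\sigma_k<t$ and that two of these balls, moving freely, are exactly tangent at time $t$. By the strong Markov property this has probability zero. Consequently, for each $S$, the probability $\Pb(t_S\in I)$ tends to zero uniformly with the length of $I$.

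For an integer $L\geq1$, let $E(x,L)$ be the event that some path in $G_I$ leads from $V_L(x)$ to the complement of $V_{8L}(x)$ using only sets $S$ of diameter at most $L$. Stopping the path at its first exit, we see that this event depends only on the data in $V_{9L}(x)$. Let $\pi(L)$ be its probability.

Suppose that $E(0,10L)$ occurs, and that no set with $t_S\leq T$ and $\diam S>L$ meets $V_{80L}(0)$. The stopped path then uses only sets of diameter at most $L$. Choose $x,y\in L\Z^d\cap V_{81L}(0)$ within distance $L$ of its two ends. Both $E(x,L)$ and $E(y,L)$ occur. Moreover $|x-y|_\infty>68L$, and for such $x,y$ these events are independent. A union bound gives, with $C_1$ depending only on $d$,
\begin{equation}\label{rec}
\pi(10L)\leq C_1\pi(L)^2+C_1L^d\eta(L).
\end{equation}

By Lemma \ref{LemTail} there is $L_0$, independent of $I$, with $C_1^2L^d\eta(L)\leq\frac14$ for $L\geq L_0$. We bound $\pi(L_0)$ by the finite sum of $\Pb(t_S\in I)$ over $S\subset V_{9L_0}(0)$, and choose $\tau_0$ so that $C_1\pi(L_0)\leq\frac12$. By \eqref{rec} and induction, $C_1\pi(L)\leq\frac12$ for all $L=10^kL_0$. For these $L$ we then have $\pi(10L)\leq\frac12\pi(L)+C_1L^d\eta(L)$, so $\pi(L)\to0$ along this sequence. The component of $0$ is infinite with probability at most $\pi(L)+CL^d\eta(L)$, which tends to zero.
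\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmEx}]
Choose $0=s_0<\dots<s_N=T$ with steps at most $\tau_0$. We work on the event that all the graphs $G_k=G_{(s_{k-1},s_k]}$ have finite components, and prove the following claim by induction on $k$.

\smallskip
\emph{For every finite $D\subset\Z^d$ there is a finite $D^*$ with this property: two solutions on sets $\Lambda,\Lambda'$ with $\Lambda\cap D^*=\Lambda'\cap D^*$ have the same blocks meeting $D$ at all times $t\leq s_k$.}
\smallskip

For $k=0$ take $D^*=D$. For $k\geq1$, let $\bar D$ be the union of the components of $G_k$ that meet $D$. Let $D^*$ be the set provided for $\bar D$ at step $k-1$. The union $U$ of the blocks that meet $\bar D$ at time $s_{k-1}$ is finite and is the same for both solutions.

Let $S$ be a block of the first solution at time $s_k$ that meets $U$. It contains one of the blocks that form $U$, so it meets $\bar D$. If $S$ equals that block, then $S\subset U$. Otherwise $t_S\in(s_{k-1},s_k]$, so $S$ lies in one component of $G_k$, and $S\subset\bar D\cap\Lambda\subset U$. Thus $U$ is a union of blocks at time $s_k$, and the same holds for the second solution. By Definition \ref{DefSol}, both coincide on $U$ with the $U$-system up to time $s_k$. This proves the claim.

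Taking $\Lambda=\Lambda'$ gives uniqueness. The claim also shows that the droplets of the finite systems $\Lambda\cap V_n(0)$ that meet a given finite set do not depend on $n$, in all of $[0,T]$, once $n$ is large. A finite union of limiting blocks is a union of droplets of these systems for large $n$. So the limit is a solution, by Lemma \ref{LemCons}. On the same event the argument applies to every smaller final time, so it suffices to consider integer $T$.

The solution on $\Lambda$ is a measurable function of the data in $\Lambda$, and it is adapted, being a limit of finite systems. Covariance for $\Lambda=\Z^d$ follows from uniqueness. Finally $m_t\leq(1+\diam S_t(0))^d$, so Lemma \ref{LemTail} gives the finiteness of the moments.
\end{proof}

\begin{remark}
The same proof constructs the ballistic aggregation model of \cite{CPY} for $\phi<\phi_d$. In that model the grains have velocities, and a droplet moves with the mean velocity of its grains. Suppose that the velocities are independent, independent of the $\xi_i$, and have a common density supported in $\{|v|\leq\bar v\}$. Then $|W_i(t)|\leq\bar vt$, so $\eta(L)=0$ for large $L$ by Proposition \ref{PropLoc}. Multiplying all the velocities by $\lambda>0$ divides $t_S$ by $\lambda$, so $t_S$ has no atoms in $(0,\infty)$. These were the only two places where Brownian motion was used.
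\end{remark}

\section{Moment estimates}\label{SecMom}

For $\theta>0$ we set
\[
F_\theta(t)=\E\,m_t^{-\theta}.
\]
This function is positive and nonincreasing, with $F_\theta(0)=1$. For $\alpha>-2/d$ we say that $(\mathrm H_\theta)$ holds if $F_\theta(t)\leq Ct^{-z\theta}$ for $t\geq1$.

\subsection{Positive moments}

The droplet $S_t(i)$ lies in the ball with centre $x_i$ and radius
\[
R_i(t)=|X_i(t)-x_i|+r(|S_t(i)|).
\]

\begin{proposition}\label{PropUp}
Let $\alpha>-2/d$, $\phi<\phi_d$ and $p\geq2$. If $\alpha>0$, assume also $(\mathrm H_{\alpha p/2})$. Then
\[
\|m_t^{1/d}\|_p+\|R_0(t)\|_p\leq Ct^{z/d},\qquad t\geq1.
\]
\end{proposition}

\begin{proof}
By Jensen's inequality and \eqref{MT1},
\[
\E\Big(\frac1{m_t}\sum_{i\in S_t(0)}|W_i(t)|^2\Big)^{p/2}\leq\E\Big[\frac1{m_t}\sum_{i\in S_t(0)}|W_i(t)|^p\Big]=\E|W_0(t)|^p .
\]
Thus \eqref{size} implies that $Y:=\|m_t^{1/d}\|_p$ satisfies
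\begin{equation}\label{Y}
\delta Y\leq\sqrt d+\|W_0(t)\|_p .
\end{equation}
Each coordinate of $W_0$ is a continuous martingale with quadratic variation $\int_0^tm_s^{-\alpha}ds$. The Burkholder--Davis--Gundy and Minkowski inequalities give
\begin{equation}\label{BDG}
\|W_0(t)\|_p^2\leq C\int_0^t\|m_s^{-\alpha}\|_{p/2}\,ds .
\end{equation}

If $\alpha>0$, the integrand is at most $Cs^{-z\alpha}$. Since $1-z\alpha=2z/d>0$, we obtain $\|W_0(t)\|_p\leq Ct^{z/d}$.

If $\alpha\leq0$, then $m_s\leq m_t$ and Jensen's inequality bound the integrand by $Y^{-\alpha d}$. Here $1\leq Y<\infty$ by Theorem \ref{ThmEx}. Hence \eqref{Y} gives $Y\leq C\sqrt t\,Y^{-\alpha d/2}$, that is, $Y\leq Ct^{z/d}$. Then \eqref{BDG} again gives $\|W_0(t)\|_p\leq Ct^{z/d}$.

In both cases \eqref{Y} bounds $Y$. Finally, $R_0(t)\leq|W_0(t)|+(2d+1)\,r(m_t)$ by \eqref{split} and Lemma \ref{LemJump}.
\end{proof}

\subsection{Decrease of the negative moments}

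Fix a time $s$ and a dyadic number $M$. A droplet of $\Pi_s$ is of \emph{class $M$} if its mass is in $[M,2M)$. Let $N_L$ be the number of such droplets with centre in $[0,L)^d$, and put
\begin{equation}\label{mun}
\mu=\Pb(M\leq m_s<2M),\qquad n=\E N_1 .
\end{equation}
By \eqref{MT2}, $\E N_L=nL^d$ and $\mu/(2M)\leq n\leq\mu/M$.

The first two lemmas concern droplets of the same class that are close to each other. They hold for every $\alpha\in\R$, every $\phi$, and every adapted and covariant global solution. We fix $\nu>d-2$.

\begin{lemma}\label{LemPair}
Let $\ell^d\geq M$ and $\tau=3^{|\alpha|}M^\alpha\ell^2$. Let $A,A'\in\Pi_s$ be distinct droplets of class $M$ whose centres are at distance at most $\sqrt d\,\ell$. Given $\F_s$, with probability at least $c\,(M/\ell^d)^{\nu/d}$ one of them belongs at time $s+\tau$ to a droplet of at least $\frac54$ times its mass.
\end{lemma}

\begin{proof}
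We recall a hitting estimate. A standard Brownian motion started within distance $\sqrt d$ of the origin spends a mean time at least $c\rho^d$ in the ball of radius $\rho\leq1$ during $[0,1]$. By the strong Markov property, this mean time is at most the probability of hitting the ball before time $1$, multiplied by
\[
\int_0^1\min\{1,C\rho^dv^{-d/2}\}\,dv\leq C\rho^2\log(e/\rho).
\]
So the hitting probability is at least $c\rho^\nu$.

Let $\sigma$ be the first time at which the growth in the statement has occurred for $A$ or for $A'$. In $[s,\sigma)$ the droplets containing $A$ and $A'$ are distinct, keep their leaders $j\neq j'$, and have masses $m(t),m'(t)\in[M,3M]$. For $t\geq\sigma$ set $m(t)=m'(t)=M$. The process
\[
Z(t)=\int_s^t\big(m^{-\alpha/2}\,dB_j-m'^{-\alpha/2}\,dB_{j'}\big)
\]
is a continuous martingale. Its coordinates are orthogonal and have the common quadratic variation $\Theta(t)=\int_s^t(m^{-\alpha}+m'^{-\alpha})$, with $\Theta(s+\tau)\geq\ell^2$. By L\'evy's characterization, $Z=\tilde B\circ\Theta$ for a standard Brownian motion $\tilde B$ independent of $\F_s$.

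We apply the hitting estimate after rescaling by $\ell$, with $\rho=r(M)/\ell$. With conditional probability at least $c\,(M/\ell^d)^{\nu/d}$, there is $t\in[s,s+\tau]$ such that
\[
|X_A(s)-X_{A'}(s)+Z(t)|\leq r(M)\leq\tfrac12\big(r(|A|)+r(|A'|)\big).
\]
Suppose that $t<\sigma$. Since $(5/4)^{1/d}-1\leq1/(4d)$, Lemma \ref{LemJump} bounds the jumps of the two centres in $(s,t]$ by $\frac12r(|A|)$ and $\frac12r(|A'|)$. The two droplets would then intersect at time $t$, which is impossible. Hence $\sigma\leq s+\tau$ on this event.
\end{proof}

\begin{lemma}\label{LemCrowd}
Let $\theta>0$, and let $\ell\leq L$ be dyadic with $\ell^d\geq M$. Suppose that an event $H\in\F_s$ satisfies
\begin{equation}\label{crowd}
\E[N_L\one_H]\geq\tfrac12\,nL^d,\qquad \Pb(H)\leq\tfrac14\,n\ell^d .
\end{equation}
Then, with $\tau=3^{|\alpha|}M^\alpha\ell^2$,
\[
F_\theta(s)-F_\theta(s+\tau)\geq c\,M^{-\theta}\mu\,(M/\ell^d)^{\nu/d}.
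\]
\end{lemma}

\begin{proof}
Divide $[0,L)^d$ into cubes of side $\ell$. In each of them group the droplets of class $M$ into disjoint pairs, in an $\F_s$-measurable way, leaving at most one unpaired. The expected number of pairs is at least
\[
\tfrac12\,\E\big[(N_L-(L/\ell)^d)\one_H\big]\geq\tfrac18\,nL^d .
\]
We apply Lemma \ref{LemPair} to each pair. By \eqref{MT2},
\[
\frac1M\,\Pb\big(M\leq m_s<2M,\ m_{s+\tau}\geq\tfrac54m_s\big)\geq c\,n\,(M/\ell^d)^{\nu/d}.
\]
On the event on the left, $m_s^{-\theta}-m_{s+\tau}^{-\theta}\geq cM^{-\theta}$. Elsewhere this difference is nonnegative. Since $Mn\geq\mu/2$, the claim follows.
\end{proof}

The next lemma describes the capture of a small droplet by its surroundings. It is needed only for case (iii) of Theorem \ref{ThmMain}, and concerns the solution of Theorem \ref{ThmEx}.

\begin{lemma}\label{LemAbs}
Let $\theta\geq1$, let $L$ be dyadic with $L^d\geq8M$, and put $\tau=M^\alpha L^2$. Let $G$ be the event that at time $s+\tau$ the droplets contained in $Q'=[-2L,3L]^d$ have total mass at least $L^d/2$. Let $H=\{\Pb(G\mid\F_s)<\frac12\}$. Then
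\begin{equation}\label{void}
\Pb(H)\leq4\,\Pb\big(R_0(s+\tau)>L\big).
\end{equation}
Moreover, if $\E[N_L\one_H]\leq\frac12nL^d$, then $F_\theta(s)-F_\theta(s+\tau)\geq cM^{-\theta}\mu$.
\end{lemma}

\begin{proof}
If at least half of the $L^d$ grains $i\in[0,L)^d$ satisfy $R_i(s+\tau)\leq L$, then $G$ occurs. Two applications of Markov's inequality give \eqref{void}.

Fix a finite set $A$ with $M\leq|A|<2M$. We work on the $\F_s$-measurable event that $A\in\Pi_s$ and $X_A(s)\in[0,L)^d$. Let $\Omega$ be the union of the balls at time $s+\tau$ in the solution on $\Z^d\setminus A$. Let $Z$ be the centre, at the same time, of the single droplet of the $A$-system. The set $\Omega$ depends only on the data outside $A$. Given these data and $\F_s$, the point $Z$ is Gaussian with mean $X_A(s)$ and covariance $|A|^{-\alpha}\tau\,\mathrm{Id}$. Its density is therefore at least $cL^{-d}$ on $Q'$.

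If $A\in\Pi_{s+\tau}$, the other blocks form a solution on $\Z^d\setminus A$ in $[0,s+\tau]$. By uniqueness, their balls at time $s+\tau$ make up $\Omega$. In that case $Z\notin\Omega$. If $G$ occurs as well, the volume of $\Omega\cap Q'$ is at least $\phi\,(L^d/2-2M)\geq\phi L^d/4$. Thus $\pi_A:=\Pb(A\notin\Pi_{s+\tau}\mid\F_s)$ satisfies
\[
\pi_A\geq\Pb(Z\in\Omega\mid\F_s)\geq cL^{-d}\,\E[\operatorname{vol}(\Omega\cap Q')\mid\F_s]\geq c\,\big(\Pb(G\mid\F_s)-\pi_A\big).
\]
It follows that $\pi_A\geq c$ outside $H$. We sum over $A$ and use $\E[N_L\one_{H^c}]\geq\frac12nL^d$. By \eqref{MT2},
\begin{equation}\label{coll}
\Pb(M\leq m_s<2M,\ m_{s+\tau}>m_s)\geq cMn\geq c\mu .
\end{equation}

If a droplet $S\in\Pi_{s+\tau}$ is the union of two or more droplets $A\in\Pi_s$, then
\[
\sum_{i\in S}|S_s(i)|^{-\theta}=\sum_A|A|^{1-\theta}\geq2|S|^{1-\theta},
\]
because $\theta\geq1$. With $K=\{m_{s+\tau}>m_s\}$, formula \eqref{MT1} at time $s+\tau$ gives $\E[m_s^{-\theta}\one_K]\geq2\,\E[m_{s+\tau}^{-\theta}\one_K]$. Hence $F_\theta(s)-F_\theta(s+\tau)\geq\frac12\E[m_s^{-\theta}\one_K]$, and \eqref{coll} completes the proof.
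\end{proof}

\section{Long time asymptotics}\label{SecLong}

\subsection{The growth law}

In this subsection $\alpha>-2/d$ and $\phi<\phi_d$. We first reduce $(\mathrm H_\theta)$ to a statement about one class of droplets. It says that a class far below the scale $t^z$, if it carries too much mass, is depleted at a rate much larger than $1/t$.

\begin{lemma}\label{LemIter}
Let $\theta>0$. Suppose that there are $\varepsilon,c_0,u_0>0$ with the following property. Whenever $t\geq1$, $s\in[t,2t]$ and a dyadic $M$ satisfy
\begin{equation}\label{hyp}
u:=M/t^z\leq u_0,\qquad\mu\geq u^{\theta+\varepsilon},
\end{equation}
with $\mu$ as in \eqref{mun}, there is $\tau\geq1$ such that
\begin{equation}\label{goal}
F_\theta(s)-F_\theta(s+\tau)\geq c_0\,u^{-2\varepsilon}\,\frac\tau t\,M^{-\theta}\mu .
\end{equation}
Then $(\mathrm H_\theta)$ holds.
\end{lemma}

\begin{proof}
Write $F=F_\theta$, $\Gamma=1+z\theta\log3$ and $c_1=(1-2^{-\varepsilon})/2$. Choose $u_1\leq\min\{u_0,1\}$ with $c_0c_1u_1^{-\varepsilon}\geq\Gamma$, and put $K=\max\{2u_1^{-\theta},1/c_1\}$.

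Let $s\in[t,2t]$, and suppose that $F(s)\geq Kt^{-z\theta}$. The classes with $u>u_1$ contribute at most $(u_1t^z)^{-\theta}\leq F(s)/2$ to $F(s)$. The sum of $u^\varepsilon$ over the other classes is at most $1/(2c_1)$. So one of the latter satisfies
\[
M^{-\theta}\mu\geq c_1u^\varepsilon F(s).
\]
For this class $\mu\geq c_1Ku^{\theta+\varepsilon}\geq u^{\theta+\varepsilon}$. Then \eqref{goal} gives
\[
F(s+\tau)\leq(1-\Gamma\tau/t)\,F(s).
\]
Since $F>0$, this also forces $\tau\leq t$.

We repeat this step from $s=t$ until $F(s)<Kt^{-z\theta}$ or $s>2t$. As $1\leq\tau\leq t$, the process stops after finitely many steps, at some $s\leq3t$. By monotonicity,
\[
F(3t)\leq\max\{Kt^{-z\theta},\,e^{-\Gamma}F(t)\}.
\]
Since $e^{-\Gamma}\leq3^{-z\theta}$, the function $t^{z\theta}F(t)$ is bounded along $t=3^k$. Hence it is bounded for all $t\geq1$.
\end{proof}

\begin{proposition}\label{PropLow}
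\begin{itemize}
\item[(a)] $(\mathrm H_\theta)$ holds for $0<\theta<1/z$.
\item[(b)] Let $\alpha>0$, and suppose that $(\mathrm H_{\theta_1})$ holds for some $\theta_1\geq\alpha$. Then $(\mathrm H_\theta)$ holds for $1\leq\theta<\theta_1+1/z$.
\end{itemize}
\end{proposition}

\begin{proof}
We verify the assumption of Lemma \ref{LemIter}. In each case we choose below a number $\lambda\in(0,1/z)$. Given $\lambda$, we fix $\nu>d-2$ with $\lambda(\nu+2)/d<1/z$, and require
\[
2\varepsilon\leq1/z-\lambda(\nu+2)/d .
\]
Assume \eqref{hyp}, with $u_0\leq1$ small. Let $\ell$ be the smallest dyadic number with $\ell^d\geq Mu^{-\lambda}$. Then
\begin{equation}\label{nl}
n\ell^d\geq\tfrac12\,\mu\,u^{-\lambda}\geq\tfrac12\,u^{\theta+\varepsilon-\lambda}.
\end{equation}
We have $M^{\alpha+2/d}=M^{1/z}=u^{1/z}t$. So the time $\tau$ of Lemma \ref{LemCrowd} satisfies $1\leq\tau\leq Ct\,u^{1/z-2\lambda/d}$, and
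\[
(M/\ell^d)^{\nu/d}\geq c\,u^{\lambda\nu/d}\geq c\,\frac\tau t\,u^{\lambda(\nu+2)/d-1/z}\geq c\,\frac\tau t\,u^{-2\varepsilon}.
\]
Therefore \eqref{goal} holds whenever \eqref{crowd} is satisfied for some dyadic $L\geq\ell$ and some $H\in\F_s$.

(a) Choose $\lambda\in(\theta,1/z)$ and $\varepsilon<\lambda-\theta$. By \eqref{nl}, $n\ell^d\geq4$ if $u_0$ is small. Then \eqref{crowd} holds with $L=\ell$ and $H$ the whole probability space.

(b) Choose $\lambda\in(0,1/z)$ with $\theta-\lambda<\theta_1$, and put $p=2\theta_1/\alpha\geq2$. Note that $1+\alpha d/2=d/(2z)>\lambda$. We can therefore fix $\kappa\in(0,\alpha/2)$, close to $\alpha/2$, and then $\varepsilon$, so that
\[
1+\kappa d>\lambda,\qquad\kappa p>\theta+\varepsilon-\lambda,\qquad2\varepsilon\leq\alpha-2\kappa .
\]
Let $L$ be the smallest dyadic number with $L^d\geq t^zu^{-\kappa d}=Mu^{-1-\kappa d}$. Then $L\geq\ell$. If $u_0$ is small, we also have $L^d\geq8M$ and
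\begin{equation}\label{tau}
1\leq\tau':=M^\alpha L^2\leq4t\,u^{\alpha-2\kappa}\leq t .
\end{equation}
Let $H$ be the event of Lemma \ref{LemAbs}. Since $s+\tau'\in[t,3t]$, estimate \eqref{void} and Proposition \ref{PropUp} give
\[
\Pb(H)\leq C\,(t^{z/d}/L)^p\leq Cu^{\kappa p}.
\]
By \eqref{nl}, this is at most $\frac14n\ell^d$ if $u_0$ is small.

There are now two alternatives. If $\E[N_L\one_H]\geq\frac12nL^d$, then \eqref{crowd} holds, and so does \eqref{goal}. Otherwise Lemma \ref{LemAbs} and \eqref{tau} give
\[
F_\theta(s)-F_\theta(s+\tau')\geq cM^{-\theta}\mu\geq c\,u^{-2\varepsilon}\,\frac{\tau'}t\,M^{-\theta}\mu,
\]
which is \eqref{goal} with the time $\tau'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
We begin with the upper bounds in \eqref{law}. By Jensen's inequality, the upper bound for an exponent $q$ implies it for all exponents between $0$ and $q$.

Proposition \ref{PropLow}(a) covers $-1/z<q<0$. If $\alpha>0$, it includes $(\mathrm H_\alpha)$, because $\alpha<1/z$. Hence Proposition \ref{PropUp} with $p=2$ covers $q=2/d$ for every $\alpha>-2/d$. If $\alpha\leq0$, that proposition covers all $q>0$. This gives the upper bounds in (i) and (ii).

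In case (iii) we have $2/z>1$, so there is $\theta_1\in[\alpha,1/z)$ with $\theta_1+1/z>1$. Proposition \ref{PropLow}(b) and Jensen's inequality give $(\mathrm H_\theta)$ for all $\theta<\theta_1+1/z$. Each further application extends the range by $1/z$, so $(\mathrm H_\theta)$ holds for every $\theta>0$. Proposition \ref{PropUp} then applies with every $p\geq2$.

In all cases one positive and one negative moment of $m_t/t^z$ are bounded for $t\geq1$. This gives tightness in $(0,\infty)$. In particular there is $K$ such that $\Pb(K^{-1}\leq m_t/t^z\leq K)\geq\frac12$ for $t\geq1$. Hence $\E\,m_t^q\geq\frac12K^{-|q|}t^{zq}$ for every $q$.
\end{proof}

\subsection{Gelation}

\begin{proof}[Proof of Theorem \ref{ThmGel}]
Suppose that such a solution exists. Put $\theta=-\frac14(\alpha+\frac2d)>0$ and $\nu=d-1$. At each time $s$ the numbers $\mu$ of the different classes add up to one. So some class has $\mu\geq(1-2^{-\theta})M^{-\theta}$.

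Let $\ell$ be the smallest dyadic number with $\ell^d\geq8M/\mu$. Then \eqref{crowd} holds with $L=\ell$ and $H$ the whole probability space. Lemma \ref{LemCrowd} provides a time $0<\tau\leq CM^{-4\theta}\mu^{-2/d}$ such that
\[
F_\theta(s)-F_\theta(s+\tau)\geq c\,M^{-\theta}\mu^{1+\nu/d}\geq c\,\tau M^{3\theta}\mu^3\geq c_*\tau,
\]
with $c_*>0$ independent of $s$. The set $\{s\geq0:F_\theta(s)\leq1-c_*s\}$ contains $0$ and is bounded. It contains its supremum, because $F_\theta$ is nonincreasing. The last inequality, applied at the supremum, gives a larger element of the set. This is a contradiction.
\end{proof}

\end{document}
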